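\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ddc}{\mathrm{dd}^{\mathrm c}}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Capa}{Cap}

\title{The Brunn--Minkowski theory of closed positive currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the transcendental Morse inequality for closed positive $(1,1)$-currents with arbitrary singularities on a compact K\"ahler manifold. As applications, we determine the equality cases in the log-concavity theorem of Darvas--Di Nezza--Lu, characterize the ordering of singularities numerically, and solve the Minkowski problem for closed positive currents of bidimension $(1,1)$.
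\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper shows that the singularity types of closed positive $(1,1)$-currents obey the main existence and uniqueness theorems of convex geometry, with no restriction on the nature of the singularities.

Fix a connected compact K\"ahler manifold $(X,\omega)$ of dimension $n\geq 2$. Xia \cite{Xia26} has identified the nef and big b-divisors over $X$ with the non-divisorial closed positive $(1,1)$-currents of positive volume, taken modulo $\mathcal I$-equivalence. This relation remembers only the Lelong numbers on the modifications of $X$. In the toric setting the resulting objects are convex bodies, and their intersection numbers are mixed volumes.

Monge--Amp\`ere equations are governed by a finer relation, $P$-equivalence, and by the non-pluripolar masses
\[
(T_1,\dots,T_n):=\int_X\langle T_1\wedge\dots\wedge T_n\rangle
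\]
of \cite{BEGZ10}. The two theories agree on the $\mathcal I$-good currents, which can be approximated by K\"ahler classes on modifications. For other currents the b-divisor does not even determine the mass, see Example~\ref{ex:notgood}. The Brunn--Minkowski inequality nevertheless holds for all currents. This was conjectured in \cite{BEGZ10} and proved by Darvas--Di Nezza--Lu \cite{DDNL21a}. To go further, one has to be able to \emph{subtract} one singularity from another with sharp control of the mass. Our first theorem does this.

We write $\langle S\rangle$ for the non-pluripolar part of $S$, and call $S$ \emph{non-pluripolar} if $S=\langle S\rangle$. The relations $\preceq_P$ and $\sim_P$ are recalled in Section~\ref{subsec:order}. In this paper they only relate cohomologous currents.

\begin{theorem}\label{thm:morse}
Let $T$ and $S$ be closed positive $(1,1)$-currents on $X$ such that $(T^n)>n(T^{n-1},S)$. Then there is a closed positive $(1,1)$-current $R$ with
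\[
R+\langle S\rangle\preceq_P T\qquad\text{and}\qquad (R^n)\geq (T^n)-n(T^{n-1},S).
\]
\end{theorem}

For K\"ahler forms $T$ and $S$, this is the transcendental Morse inequality conjectured in \cite{BDPP13}. Its qualitative part is due to Popovici \cite{Pop16}. The inequality itself was proved by Witt Nystr\"om \cite{WN19b} on projective manifolds and recently by Tosatti \cite{Tos26} in general. If $T$ and $S$ have analytic singularities, Theorem~\ref{thm:morse} reduces to Tosatti's theorem on a resolution. No such reduction is available in general, and our proof does not use that theorem.

The first application is the equality case in the theorem of Darvas--Di Nezza--Lu.

\begin{theorem}\label{thm:equality}
Let $T_1,\dots,T_n$ be closed positive $(1,1)$-currents on $X$ with $(T_i^n)>0$. Then
\[
(T_1,\dots,T_n)=\prod_{i=1}^n(T_i^n)^{1/n}
\]
if and only if the $n$ currents $(T_i^n)^{-1/n}\langle T_i\rangle$ are cohomologous and $P$-equivalent.
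\end{theorem}

For nef and big classes this is Teissier's proportionality problem, solved by Boucksom--Favre--Jonsson \cite{BFJ09} in the algebraic case and by Fu--Xiao \cite{FX19} in the K\"ahler case. See \cite{LX19} for big and movable divisor classes.

A central observation of \cite{Xia26} is that numerical data determine a non-divisorial current modulo $\mathcal I$-equivalence. The second application shows that mixed masses detect the $P$-singularity type. It is a version for singularity types of the duality between the pseudoeffective and the movable cones.

\begin{theorem}\label{thm:duality}
Let $S$ and $T$ be non-pluripolar closed positive $(1,1)$-currents on $X$ with $(T^n)>0$. The following are equivalent:
\begin{enumerate}
\item $R+S\preceq_P T$ for some closed positive $(1,1)$-current $R$;
\item $(S,U^{n-1})\leq (T,U^{n-1})$ for every closed positive $(1,1)$-current $U$.
\end{enumerate}
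\end{theorem}

The third application is the analogue of Minkowski's theorem, by which a convex body can be constructed from its surface area measure. Let $\Gamma$ be a closed positive current of bidimension $(1,1)$ which does not charge pluripolar sets. For a closed positive $(1,1)$-current $S=\eta+\ddc\psi$, with $\eta$ smooth, set
\begin{equation}\label{eq:GammaS}
\Gamma\cdot S:=\lim_{M\to\infty}\int_{\{\psi>-M\}}\bigl(\eta+\ddc\max(\psi,-M)\bigr)\wedge\Gamma .
\end{equation}
This is the mass of the relative non-pluripolar product of Vu \cite{Vu21}. As $S$ varies, these numbers record the cohomology class of $\Gamma$, together with the mass that $\Gamma$ loses on the poles of each quasi-plurisubharmonic function.

\begin{theorem}\label{thm:minkowski}
For $\Gamma$ as above, the following are equivalent:
\begin{enumerate}
\item there is a non-pluripolar closed positive $(1,1)$-current $T$ with $(T^n)>0$ such that
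\[
\Gamma\cdot S=(T^{n-1},S)
\]
for every closed positive $(1,1)$-current $S$;
\item there is $c>0$ such that $\Gamma\cdot S\geq c\,(\omega^{n-1},S)$ for every such $S$.
\end{enumerate}
The class of $T$ is unique, and $T$ is unique modulo $P$-equivalence. The two conditions hold whenever the absolutely continuous part of $\Gamma$ is positive definite on a set of positive Lebesgue measure.
\end{theorem}

We deduce this from Theorem~\ref{thm:degree}, which characterizes the functionals $(T^{n-1},\cdot)$ axiomatically. The closest earlier results concern projective varieties. Lehmann--Xiao \cite{LX19} showed that a curve class in the interior of the movable cone is the positive $(n-1)$-th power of a unique big and movable divisor class. Dang--Favre \cite{DF22} showed that a big and basepoint free curve class is a power of a nef b-divisor. The statement for transcendental b-divisors is the $\mathcal I$-good case of ours, see Corollary~\ref{cor:bdiv}.

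Let us describe the proofs. The idea of combining a Monge--Amp\`ere equation with Lamari's Hahn--Banach duality \cite{Lam99} is due to Chiose \cite{Chi16} and was sharpened in \cite{Pop16}. The convex set used in our separation argument is taken from \cite[Proposition~2.3]{Tos26}. We separate it from the compact set of currents which are more singular than $T$, so the test metrics need not be Gauduchon. The main difficulty is that the method rests on nonlinear pointwise inequalities between eigenvalues, while the coefficients of $S$ are measures. Regularizing $S$ in its class does not help, because it restores the mass lost on the poles. Proposition~\ref{prop:approx} replaces $S$ by a \emph{non-closed} bounded form, which is almost dominated by $S$ uniformly against all non-pluripolar products. The same proposition drives the proof of Theorem~\ref{thm:equality}.

\subsection*{Further directions}

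All our results require positive mass, and we do not know how to describe the currents $\Gamma$ for which condition (2) of Theorem~\ref{thm:minkowski} fails. The stability estimate in Proposition~\ref{prop:stability} is much weaker than Diskant's inequality for convex bodies, and we expect that the sharp form holds. Finally, the K\"ahler assumption is used throughout, and we prove nothing about the conjectures of \cite{BDPP13} on general compact complex manifolds.

\section{Preliminaries}

From now on, the word \emph{current} without further qualification means a closed positive $(1,1)$-current on $X$. We write $\|T\|=\int_XT\wedge\omega^{n-1}$, and we call $(T^n)$ the \emph{mass} of $T$.

\subsection{Non-pluripolar products}

The product $\langle T_1\wedge\dots\wedge T_p\rangle$ is closed and positive, does not charge pluripolar sets, is local in the plurifine topology, and is symmetric and multilinear \cite[Section~1]{BEGZ10}. If $T_1$ has bounded potentials, it equals the Bedford--Taylor product $T_1\wedge\langle T_2\wedge\dots\wedge T_p\rangle$, see \cite[Section~3]{Vu21}.

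We write $T\preceq T'$ if $T=\theta+\ddc\varphi$ and $T'=\theta+\ddc\varphi'$ for the same smooth form $\theta$, with $\varphi\leq\varphi'+C$ for some constant $C$.

\begin{theorem}\label{thm:known1}
Let $T_1,\dots,T_n$ and $T_1',\dots,T_n'$ be currents.
\begin{enumerate}
\item If $T_i\preceq T_i'$ for all $i$, then $(T_1,\dots,T_n)\leq(T_1',\dots,T_n')$.
\item We have $(T_1,\dots,T_n)\geq\prod_i(T_i^n)^{1/n}$. In particular, $T\mapsto(T^n)^{1/n}$ is superadditive.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem~1.1]{DDNL18}, which extends \cite{WN19a}. Part (2) is \cite[Theorem~B]{DDNL21a}.

There is a constant $C$ such that the class $C\|T\|\{\omega\}-\{T\}$ is K\"ahler for every current $T\neq0$. Hence (1) gives, with another constant $C$ depending only on $(X,\omega)$,
\begin{equation}\label{eq:massbound}
(T_1,\dots,T_n)\leq C\,(T_1,\omega^{n-1})\,\|T_2\|\cdots\|T_n\|,\qquad (T_1,\omega^{n-1})=\|\langle T_1\rangle\|\leq\|T_1\|.
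\end{equation}
The current $T-\langle T\rangle$ is carried by a pluripolar set, so its non-pluripolar part vanishes. By \eqref{eq:massbound}, the number $(T_1,\dots,T_n)$ therefore depends only on the $\langle T_i\rangle$. We denote by $\mathcal P$ the convex cone of non-pluripolar currents.

Let $T_{\ac}$ denote the absolutely continuous part of $T$. It is a semipositive form with $L^1$ coefficients, and products of such forms are taken pointwise.

\begin{lemma}\label{lma:ac}
Let $T,T_1,\dots,T_p$ be currents, where $p$ is $n-1$ or $n$.
\begin{enumerate}
\item We have $\langle T_1\wedge\dots\wedge T_p\rangle\geq T_{1,\ac}\wedge\dots\wedge T_{p,\ac}$.
\item If $\langle T^n\rangle\geq f\omega^n$ with $f\geq0$ measurable, then $T_{\ac}^n\geq f\omega^n$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are local and standard. We recall the arguments.

(1) Let $u_i$ be a local potential of $T_i$, and let $u_i^\epsilon\searrow u_i$ be its regularizations by convolution. Then $\ddc u_i^\epsilon\to T_{i,\ac}$ almost everywhere. With $G_k=\bigcap_i\{u_i>-k\}$, we have
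\[
\bigwedge_i\ddc\max(u_i^\epsilon,-k)\geq \mathbf 1_{G_k}\bigwedge_i\ddc u_i^\epsilon .
\]
Let $\epsilon\to0$, using the Bedford--Taylor convergence theorem on the left and Fatou's lemma on the right. Then multiply by $\mathbf 1_{G_k}$ and let $k\to\infty$.

(2) Let $H$ be a K\"ahler form with constant coefficients in a chart. The mixed Monge--Amp\`ere inequality \cite[Proposition~1.11]{BEGZ10} gives $T\wedge H^{n-1}\geq(f\omega^n/H^n)^{1/n}H^n$. Hence the same inequality holds almost everywhere for $T_{\ac}$, simultaneously for a countable dense set of forms $H$. Optimizing in $H$ at each point gives the claim.
\end{proof}

\subsection{Comparison of singularities}\label{subsec:order}

Let $T=\theta+\ddc\varphi$ be a current of positive mass. Define
\[
\varphi^\sharp=P_\theta[\varphi]:=\bigl(\sup\{v\in\PSH(X,\theta): v\leq0,\ v\leq\varphi+C\text{ for some }C\}\bigr)^*,\qquad T^\sharp:=\theta+\ddc\varphi^\sharp .
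\]
We write $S\preceq_PT$ if $S\preceq T^\sharp$, and we let $\mathcal K(T)$ be the set of all such currents $S$. Two currents of positive mass are \emph{$P$-equivalent}, written $S\sim_PT$, if $S\preceq_PT$ and $T\preceq_PS$.

\begin{theorem}[Darvas--Di Nezza--Lu]\label{thm:known2}
Let $T=\theta+\ddc\varphi$ be a current of positive mass.
\begin{enumerate}
\item The currents $T$ and $T^\sharp$ have the same mass, and $P_\theta[\varphi^\sharp]=\varphi^\sharp$.
\item For each $b>1$, there is $v\in\PSH(X,\theta)$ with $v+(b-1)\varphi^\sharp\leq b\varphi$.
\item For each bounded measurable $f\geq0$ with $\int_Xf\omega^n=(T^n)$, there is $T'\in\mathcal K(T)$ with $\langle T'^n\rangle=f\omega^n$.
\end{enumerate}
\end{theorem}

See \cite[Remark~2.5, Theorem~3.12]{DDNL18} for (1), \cite[Lemma~4.3]{DDNL21b} for (2), and \cite[Theorem~A]{DDNL21a} for (3).

By (1), the elements of $\mathcal K(T)$ are the currents $\theta+\ddc v$ with $\sup_Xv=0$ and $v\leq\varphi^\sharp$. So the convex set $\mathcal K(T)$ is weakly compact.

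The next relation compares currents in different classes. It corresponds to the inclusion of convex bodies up to translation.

\begin{definition}
Let $S$ and $T$ be currents. We write $S\sqsubseteq T$ if for each $r\in(0,1)$ there is a current $R$ with $rS+R\preceq T$.
\end{definition}

This relation is reflexive and transitive, and it is compatible with sums and positive multiples. It holds as soon as $rS\sqsubseteq T$ for all $r\in(0,1)$. If $S\sqsubseteq T$, then $\|S\|\leq\|T\|$. By Theorem~\ref{thm:known1}, the mixed masses are increasing in each variable with respect to $\sqsubseteq$.

\begin{lemma}\label{lma:order}
Assume that $(T^n)>0$. Then $S\sqsubseteq T$ if and only if $R+S\preceq_PT$ for some current $R$. Moreover, $S\sqsubseteq T\sqsubseteq S$ if and only if $S\sim_PT$.
\end{lemma}

\begin{proof}
Theorem~\ref{thm:known2}(2) says that $T^\sharp\sqsubseteq T$, which gives one implication. Conversely, suppose that $rS+R_r\preceq T$ for all $r<1$. Any cluster value of $rS+R_r$ as $r\to1$ lies in $\mathcal K(T)$ and has the form $S+R$ with $R\geq0$. If also $T\sqsubseteq S$, then $(S^n)>0$ and $\|S\|=\|T\|$, so $R=0$. The last assertion follows by symmetry.
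\end{proof}

The following variant of \cite[Example~6.10]{BBJ21} shows that b-divisors lose information even on $\mathcal P$.

\begin{example}\label{ex:notgood}
Let $K\subset\mathbb C$ be the set of sums $\sum_{j\geq1}\epsilon_j\exp(-3^j)$ with $\epsilon_j\in\{0,1\}$. Let $u$ be the logarithmic potential of the Bernoulli probability measure on $K$. Then $u=-\infty$ on $K$, and $u$ has no Lelong numbers. The function $\max(u(z),u(w))$ defines a current $T$ on $\mathbb P^2$ in the class of a line, again without Lelong numbers.

The current $T-\langle T\rangle$ has compact support in $\mathbb C^2$, so it vanishes. Outside $K\times K$ the potential is locally a maximum of two pluriharmonic functions, so $(T^2)=0$. Let $\omega$ be the Fubini--Study form in the class of a line. Then $T+\omega$ and $2\omega$ are non-pluripolar K\"ahler currents with the same b-divisor, but their masses are $3$ and $4$.
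\end{example}

\section{The Morse inequality}

\subsection{Approximation by bounded forms}

\begin{proposition}\label{prop:approx}
Let $S_1,\dots,S_m$ be currents, $g$ a Hermitian metric on $X$, and $\epsilon>0$. There are semipositive $(1,1)$-forms $B_1,\dots,B_m$ with bounded Borel coefficients such that:
\begin{enumerate}
\item for all $i$ and all currents $T_1,\dots,T_{n-1}$,
\[
\int_XB_i\wedge\langle T_1\wedge\dots\wedge T_{n-1}\rangle\leq(S_i+\epsilon\omega,T_1,\dots,T_{n-1});
\]
\item for all $1\leq p\leq n$ and all indices $i_1,\dots,i_p$,
\[
\int_XB_{i_1}\wedge\dots\wedge B_{i_p}\wedge g^{n-p}\geq\int_X\langle S_{i_1}\wedge\dots\wedge S_{i_p}\rangle\wedge g^{n-p}-\epsilon .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $S_i=\eta_i+\ddc\psi_i$ with $\psi_i\leq0$, and fix $C\geq1$ with $\eta_i+\omega\leq C\omega$ for all $i$. By Demailly's regularization theorem \cite{Dem92}, there are quasi-psh functions $\psi_{i,j}\searrow\psi_i$, smooth outside a proper analytic subset $Z_j$, such that
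\[
S_{i,j}:=\eta_i+j^{-1}\omega+\ddc\psi_{i,j}\geq0 .
\]

\textbf{Step 1}. We construct a cut-off function.

For $M\geq1$, consider the bounded $C\omega$-psh functions $u_i=\max(\psi_i,-M)$ and $u_{i,j}=\max(\psi_{i,j},-M)$. By quasi-continuity, there is a non-empty open set $O$ of arbitrarily small Monge--Amp\`ere capacity such that the restrictions of the $u_i$ to $X\setminus O$ are continuous. By Dini's theorem,
\begin{equation}\label{eq:dini}
u_{i,j}\to u_i\quad\text{uniformly on }X\setminus O .
\end{equation}
Let $V_O=\sup\{v\in\PSH(X,\omega):v\leq0\text{ on }O\}$ and $M_O=\sup_XV_O$. The function $V_O$ is $\omega$-psh and vanishes on $O$. By the comparison of the Alexander--Taylor and Monge--Amp\`ere capacities \cite{GZ05}, we have $M_O\to\infty$ as $\Capa(O)\to0$. When $M_O\geq2M$, put
\[
h=\frac{2M}{M_O}(V_O-M_O),\qquad \chi=\max\Bigl(0,\,1+\frac{h+\psi_1+\dots+\psi_m}{M}\Bigr).
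\]
Then $0\leq\chi\leq1$, and $\chi$ is $C'\omega$-psh with $C'=1+mC$. It vanishes on $O$, where $h=-2M$. It also vanishes outside the plurifine open set $G=\bigcap_i\{\psi_i>-M\}$, on which $u_i=\psi_i$ and $u_{i,j}=\psi_{i,j}$.

Let $\nu$ be the sum of the finitely many measures $\langle S_{i_1}\wedge\dots\wedge S_{i_p}\rangle\wedge g^{n-p}$. It is finite and does not charge pluripolar sets, so sets of small capacity have small $\nu$-measure. For fixed $M$, the set
\[
\{h<-1\}=\{V_O-M_O<-M_O/(2M)\}
\]
has capacity $O(M/M_O)$, since $V_O-M_O$ is $\omega$-psh with supremum $0$, see \cite{GZ05}. Choosing first $M$ large and then $\Capa(O)$ small, we can therefore arrange that
\begin{equation}\label{eq:chi}
\int_X(1-\chi^n)\,\mathrm d\nu<\epsilon .
\end{equation}
We fix $M$ and $O$, and set $B_{i,j}=\chi\mathbf 1_{X\setminus Z_j}S_{i,j}$.

\textbf{Step 2}. We prove (1) for the forms $B_{i,j}$ with $j$ large.

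Let $\Theta=\langle T_1\wedge\dots\wedge T_{n-1}\rangle$ and $w=u_{i,j}-u_i\geq0$. The measures below do not charge $Z_j$. By plurifine locality on $G$,
\[
B_{i,j}\wedge\Theta=\chi\,(\eta_i+j^{-1}\omega+\ddc u_{i,j})\wedge\Theta,\qquad
\chi\,(\eta_i+\ddc u_i)\wedge\Theta=\chi\,\langle S_i\wedge T_1\wedge\dots\wedge T_{n-1}\rangle .
\]
Hence
\[
\int_XB_{i,j}\wedge\Theta\leq(S_i+j^{-1}\omega,T_1,\dots,T_{n-1})+\int_X\chi\,\ddc w\wedge\Theta .
\]
The current $\Theta$ is closed and positive, and $\chi$, $u_i$, $u_{i,j}$ are bounded and quasi-psh, so we can integrate by parts. Since $\ddc\chi\wedge\Theta$ vanishes on the open set $O$,
\[
\int_X\chi\,\ddc w\wedge\Theta=\int_{X\setminus O}w\,\ddc\chi\wedge\Theta
\leq\int_{X\setminus O}w\,(C'\omega+\ddc\chi)\wedge\Theta
\leq C'\Bigl(\sup_{X\setminus O}w\Bigr)\int_X\omega\wedge\Theta .
\]
By \eqref{eq:dini}, this gives (1) for all $j$ larger than a bound which does not depend on $\Theta$.

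\textbf{Step 3}. We prove (2).

The function $\chi$ is bounded and quasi-continuous. The Bedford--Taylor convergence theorem \cite{BT87} and plurifine locality give, as $j\to\infty$,
\[
\int_X\bigwedge_{l=1}^pB_{i_l,j}\wedge g^{n-p}
=\int_X\chi^p\bigwedge_{l=1}^p(\eta_{i_l}+j^{-1}\omega+\ddc u_{i_l,j})\wedge g^{n-p}
\longrightarrow\int_X\chi^p\Bigl\langle\bigwedge_{l=1}^pS_{i_l}\Bigr\rangle\wedge g^{n-p}.
\]
By \eqref{eq:chi}, the inequalities in (2) hold strictly for large $j$. Fix such a $j$ for which (1) also holds. Let $B_i$ be the product of $B_{i,j}$ with the indicator function of a large compact subset of $X\setminus Z_j$. These forms are bounded. Property (1) is preserved, and so is (2), by monotone convergence.
\end{proof}

\subsection{The proof of the Morse inequality}

\begin{lemma}\label{lma:pointwise}
Let $g>0$, $\gamma\geq0$ and $B\geq0$ be real $(1,1)$-forms at a point, and let $c>0$. If $\gamma^n\geq g^n+cnB\wedge g^{n-1}$, then
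\[
\gamma\wedge g^{n-1}+c^{-1}\gamma^{n-1}\wedge B\geq g^n+2B\wedge g^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $\lambda_1\geq\dots\geq\lambda_n>0$ be the eigenvalues of $\gamma$ with respect to $g$. Put $p=\lambda_2\cdots\lambda_n$ and $s=\operatorname{tr}_gB$. Then $\lambda_1\geq(1+cs)/p$ and $n\gamma^{n-1}\wedge B\geq ps\,g^n$. By the inequality of arithmetic and geometric means,
\[
\frac{n\gamma\wedge g^{n-1}+nc^{-1}\gamma^{n-1}\wedge B}{g^n}
\geq\Bigl(\frac1p+(n-1)p^{1/(n-1)}\Bigr)+s\Bigl(\frac cp+\frac pc\Bigr)\geq n+2s .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:morse}]
We may assume that $S\in\mathcal P$. Put $D=(T^n)-n(T^{n-1},S)>0$.

\textbf{Step 1}. We show that for every Hermitian metric $g$ on $X$,
\begin{equation}\label{eq:support}
\sup_{T'\in\mathcal K(T)}\int_X(T'-S)\wedge g^{n-1}\geq D^{1/n}\Bigl(\int_Xg^n\Bigr)^{1-1/n}.
\end{equation}

Let $0<\epsilon<D$, and rescale $g$ so that $\int_Xg^n=D-\epsilon$. Both sides of \eqref{eq:support} are homogeneous of degree $n-1$ in $g$. So it suffices to bound the left-hand side from below by $D-2\epsilon$, and then to let $\epsilon\to0$.

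Set $W=n(T^{n-1},S)+\epsilon$. Every $T'\in\mathcal K(T)$ satisfies $T'\sqsubseteq T$. Hence Proposition~\ref{prop:approx} provides a bounded form $B\geq0$ such that
\begin{equation}\label{eq:B}
\int_XB\wedge g^{n-1}\geq\int_XS\wedge g^{n-1}-\epsilon,\qquad
n\int_XB\wedge\langle T'^{n-1}\rangle\leq W-\frac\epsilon2\quad\text{for all }T'\in\mathcal K(T).
\end{equation}
Adding a small multiple of $\omega$ to $B$, we may assume that $B>0$, at the cost of replacing $W-\epsilon/2$ by $W$ in \eqref{eq:B}. Define $c>0$ by
\[
cn\int_XB\wedge g^{n-1}=W .
\]
Since $D-\epsilon+W=(T^n)$, Theorem~\ref{thm:known2}(3) gives $T'\in\mathcal K(T)$ with
\[
\langle T'^n\rangle=g^n+cnB\wedge g^{n-1}.
\]
By Lemma~\ref{lma:ac}(2), we can apply Lemma~\ref{lma:pointwise} to $\gamma=T'_{\ac}$ at almost every point. Integrating, and using Lemma~\ref{lma:ac}(1), we obtain
\[
\int_XT'\wedge g^{n-1}+\frac W{cn}\geq D-\epsilon+2\int_XB\wedge g^{n-1}.
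\]
By the choice of $c$ and \eqref{eq:B}, it follows that $\int_X(T'-S)\wedge g^{n-1}\geq D-2\epsilon$.

\textbf{Step 2}. We construct $R$ by separation.

Fix a smooth positive volume form $\mu$ with $\int_X\mu=D$. Let $\mathcal C$ be the set of positive $(1,1)$-currents $R$, not necessarily closed, such that
\[
R\wedge g^{n-1}\geq(\mu/g^n)^{1/n}g^n\qquad\text{for every Hermitian metric }g .
\]
This set is convex and weakly closed, and it is stable under the addition of positive currents. By the inequality of arithmetic and geometric means, it contains the form $(\mu/g^n)^{1/n}g$ for each $g$.

Suppose that $\mathcal C$ does not meet the compact convex set $\mathcal K(T)-S$. By the Hahn--Banach theorem, there is a smooth real $(n-1,n-1)$-form $\Omega$ with
\begin{equation}\label{eq:separation}
\sup_{T'\in\mathcal K(T)}\int_X(T'-S)\wedge\Omega<\inf_{R\in\mathcal C}\int_XR\wedge\Omega .
\end{equation}
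The right-hand side is not $-\infty$, so $\Omega\geq0$. Adding a small positive multiple of $\omega^{n-1}$ to $\Omega$ preserves \eqref{eq:separation}. We may therefore assume that $\Omega=g^{n-1}$ for a Hermitian metric $g$. Taking $R=(\mu/g^n)^{1/n}g$ and using H\"older's inequality, we see that the right-hand side of \eqref{eq:separation} is at most $D^{1/n}(\int_Xg^n)^{1-1/n}$. This contradicts \eqref{eq:support}.

Hence there is $T'\in\mathcal K(T)$ such that $R:=T'-S$ lies in $\mathcal C$. The current $R$ is closed and positive. As in the proof of Lemma~\ref{lma:ac}(2), we have $R_{\ac}^n\geq\mu$ almost everywhere. So $(R^n)\geq D$ by Lemma~\ref{lma:ac}(1).
\end{proof}

By Lemma~\ref{lma:order}, the current $R$ satisfies $R+\langle S\rangle\sqsubseteq T$. This relation and the mass of $R$ are unaffected when $R$ is replaced by $\langle R\rangle$. We use Theorem~\ref{thm:morse} in this form below.

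\subsection{The numerical criterion}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
By Lemma~\ref{lma:order}, condition (1) means $S\sqsubseteq T$, and this implies (2).

Assume (2). Fix integers $l\geq N\geq1$ and put $s=N/l$. By multilinearity and \eqref{eq:massbound}, there is a constant $C$, independent of $l$, such that every current $R$ with $\|R\|\leq(1+N)\|T\|$ satisfies
\begin{equation}\label{eq:secondorder}
\bigl((R+sT)^n\bigr)-ns\bigl((R+sT)^{n-1},T\bigr)\geq(R^n)-Cs^2 .
\end{equation}
Choose $l$ so large that $CNs<(T^n)$. We construct currents $R_0=T,R_1,\dots,R_l$ with
\[
R_k+ksS\sqsubseteq(1+ks)T,\qquad(R_k^n)\geq(T^n)-Cks^2 .
\]
Suppose that $R_k$ is given, with $k<l$, and put $U=R_k+sT$. By (2) and \eqref{eq:secondorder},
\[
(U^n)-ns(U^{n-1},S)\geq(R_k^n)-Cs^2>0 .
\]
Theorem~\ref{thm:morse} gives a current $R_{k+1}$ of the required mass with $R_{k+1}+sS\sqsubseteq R_k+sT$. Adding $ksS$ to both sides completes the induction.

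For $k=l$ we find $NS\sqsubseteq(1+N)T$. Since $N$ is arbitrary, $S\sqsubseteq T$.
\end{proof}

\section{The equality case}

\subsection{Stability of Minkowski's inequality}

The next argument follows the method of inner parallel bodies, which was brought into algebraic geometry in \cite{BFJ09}. We arrange it so that Theorem~\ref{thm:known1}(2) is the only concavity property needed.

\begin{proposition}\label{prop:stability}
For each $r\in(0,1)$ there is $\delta=\delta(n,r)>0$ with the following property. If $S,T\in\mathcal P$ satisfy $(S^n)=(T^n)=1$ and $(T^{n-1},S)\leq1+\delta$, then $rS\sqsubseteq T$.
\end{proposition}

\begin{proof}
Put $a=(1-r)/2$ and $\delta=a\exp(-(n-1)a^{1-n})$. Let $t_0=\sup\{t\geq0:tS\sqsubseteq T\}$. Comparing masses gives $t_0\leq1$, and Theorem~\ref{thm:morse} gives $t_0>0$. For $t\in[0,t_0)$, define
\[
f(t)=\sup\bigl\{(R^n)^{1/n}:R+tS\sqsubseteq T\bigr\},\qquad h(t)=1-t-f(t).
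\]
By Theorem~\ref{thm:known1}, the function $f$ is concave, $f(0)=1$ and $h\geq0$. In particular $1-t/t_0\leq f(t)\leq1-t$. So $f$ is positive, continuous and decreasing on $[0,t_0)$.

Let $R+tS\sqsubseteq T$ and $\rho=(R^n)^{1/n}$. Expanding and using Theorem~\ref{thm:known1}(2), we get
\[
1+\delta\geq\bigl((R+tS)^{n-1},S\bigr)\geq(R^{n-1},S)+(\rho+t)^{n-1}-\rho^{n-1}.
\]
Hence
\begin{equation}\label{eq:derivative}
(R^{n-1},S)\leq2,\qquad(R^{n-1},S)\leq\rho^{n-1}+\delta+(n-1)(1-t-\rho).
\end{equation}
Suppose that $s>0$ and $\rho^n>ns(R^{n-1},S)$. Theorem~\ref{thm:morse}, applied to $R$ and $sS$, gives a current $R'$ with
\[
R'+(t+s)S\sqsubseteq T,\qquad(R'^n)\geq\rho^n-ns(R^{n-1},S).
\]
Now let $\rho\to f(t)$. The first inequality in \eqref{eq:derivative} yields $f(t)^n\leq2n(t_0-t)$. The second yields a bound on the right derivative of the convex function $h$:
\[
h'_+(t)\leq\frac{\delta+(n-1)h(t)}{f(t)^{n-1}} .
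\]
Since $f(t)\to0$ as $t\to t_0$, there is $t_1<t_0$ with $f(t_1)=a$. On $[0,t_1]$ we have $f\geq a$, so Gronwall's lemma gives
\[
h(t_1)\leq\delta\exp\bigl((n-1)a^{1-n}\bigr)=a .
\]
Therefore $t_0>t_1=1-a-h(t_1)\geq r$.
\end{proof}

\subsection{The mixed inequality}

\begin{lemma}\label{lma:garding}
Let $B,\gamma_1,\dots,\gamma_{n-1}$ be positive definite $(1,1)$-forms at a point, with $\gamma_i^n\geq B^n$ for all $i$. Then $B\wedge\gamma_1\wedge\dots\wedge\gamma_{n-1}\geq B^n$. Moreover, for each $r\in(0,1)$ there is $\tau=\tau(n,r)>0$ such that
\[
B\wedge\gamma_1\wedge\dots\wedge\gamma_{n-1}\leq(1+\tau)B^n\quad\Longrightarrow\quad\gamma_1\geq rB .
\]
\end{lemma}

\begin{proof}
G{\aa}rding's inequality \cite{Gar59} gives
\[
\frac{B\wedge\gamma_1\wedge\dots\wedge\gamma_{n-1}}{B^n}\geq\prod_{i=1}^{n-1}\Bigl(\frac{B\wedge\gamma_i^{n-1}}{B^n}\Bigr)^{1/(n-1)},
\]
and each factor on the right is at least $1$. This proves the first assertion. It also shows that the hypothesis of the second implies $B\wedge\gamma_1^{n-1}\leq(1+\tau)^{n-1}B^n$.

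Let $\lambda_j$ be the eigenvalues of $\gamma_1$ with respect to $B$, and let $p_j=\prod_{l\neq j}\lambda_l$. The $p_j$ have product at least $1$ and arithmetic mean at most $(1+\tau)^{n-1}$. So they tend to $1$ uniformly as $\tau\to0$, and hence so do the $\lambda_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equality}]
We may assume that $T_i\in\mathcal P$ and $(T_i^n)=1$ for all $i$. If the $T_i$ are $P$-equivalent, then $(T_1,\dots,T_n)=1$ by Lemma~\ref{lma:order}.

Conversely, assume that $(T_1,\dots,T_n)=1$, and put $a=(T_n^{n-1},T_1)$. It suffices to prove that $a\leq1$. Indeed, Proposition~\ref{prop:stability} then gives $T_1\sqsubseteq T_n$. By symmetry $T_i\sqsubseteq T_j$ for all $i,j$, and we conclude by Lemma~\ref{lma:order}.

\textbf{Step 1}. Let $L(U)=(T_1,\dots,T_{n-1},U)$. We show that $L(T_1)\leq a$.

For small $s>0$, Theorem~\ref{thm:morse} gives a current $R$ with $R+sT_1\sqsubseteq T_n$ and $(R^n)\geq1-nsa$. By Theorem~\ref{thm:known1},
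\[
1=L(T_n)\geq L(R)+sL(T_1)\geq(1-nsa)^{1/n}+sL(T_1).
\]
Letting $s\to0$ gives the claim.

\textbf{Step 2}. We produce forms for which Lemma~\ref{lma:garding} is almost an equality.

Let $s>0$ be small. Apply Proposition~\ref{prop:approx} to the two currents $T_1$ and $T_n$, with $\epsilon=s^2$. Call the resulting forms $B_1$ and $B_n$, and put
\[
B=B_n+sB_1,\qquad m=\int_XB^n .
\]
By Proposition~\ref{prop:approx}(2), we have $m\geq1+nsa-O(s^2)$, hence
\begin{equation}\label{eq:mlower}
m^{1/n}\geq1+sa-O(s^2).
\end{equation}
For $1\leq i\leq n-1$, choose $T_i'\in\mathcal K(T_i)$ with $\langle T_i'^n\rangle=B^n/m$, and set $\gamma_i=m^{1/n}T'_{i,\ac}$. Then $\gamma_i^n\geq B^n$ almost everywhere. By Lemma~\ref{lma:garding}, Lemma~\ref{lma:ac}(1), Proposition~\ref{prop:approx}(1) and Step~1,
\[
m\leq\int_XB\wedge\gamma_1\wedge\dots\wedge\gamma_{n-1}\leq m^{1-1/n}\bigl(L(T_n)+sL(T_1)+O(s^2)\bigr)\leq m^{1-1/n}\bigl(1+sa+O(s^2)\bigr).
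\]
Together with \eqref{eq:mlower}, this shows that $m=1+O(s)$ and
\begin{equation}\label{eq:deficit}
\int_X\bigl(B\wedge\gamma_1\wedge\dots\wedge\gamma_{n-1}-B^n\bigr)=O(s^2).
\end{equation}
The integrand in \eqref{eq:deficit} is non-negative.

\textbf{Step 3}. We conclude.

Fix $r\in(0,1)$, and let $E$ be the set where the inequality $\gamma_1\geq rB$ fails. By Lemma~\ref{lma:garding} and \eqref{eq:deficit}, we have $\int_EB^n=O(s^2)$, with a constant depending on $r$. Since $sB_1\leq B$, it follows that
\[
\int_EB^{n-1}\wedge B_1=O(s).
\]
Therefore, by Proposition~\ref{prop:approx}(2),
\[
\int_X\gamma_1^{n-1}\wedge B_1\geq r^{n-1}\int_{X\setminus E}B^{n-1}\wedge B_1\geq r^{n-1}\int_XB_n^{n-1}\wedge B_1-O(s)\geq r^{n-1}a-O(s).
\]
On the other hand, Lemma~\ref{lma:ac}(1) and Proposition~\ref{prop:approx}(1) give
\[
\int_X\gamma_1^{n-1}\wedge B_1\leq m^{1-1/n}\bigl((T_1^n)+O(s^2)\bigr)=1+O(s).
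\]
Letting $s\to0$ and then $r\to1$, we obtain $a\leq1$.
\end{proof}

\section{The Minkowski problem}

\subsection{Degrees}

\begin{definition}
A \emph{degree} is a function $L\colon\mathcal P\to[0,\infty)$ which is additive, positively homogeneous, and increasing with respect to $\sqsubseteq$.
\end{definition}

For example, $(T_1,\dots,T_{n-1},\cdot)$ is a degree for any currents $T_1,\dots,T_{n-1}$.

\begin{theorem}\label{thm:degree}
Let $L$ be a degree. The following are equivalent:
\begin{enumerate}
\item $L=(T^{n-1},\cdot)$ for some $T\in\mathcal P$ of positive mass;
\item there is $c>0$ such that $L(S)\geq c\|S\|$ for all $S\in\mathcal P$;
\item the number $m(L):=\inf\{L(S):S\in\mathcal P,\ (S^n)=1\}$ is positive.
\end{enumerate}
In this case $(T^n)^{1-1/n}=m(L)$, and any two such currents $T$ are cohomologous and $P$-equivalent.
\end{theorem}

The variational problem in (3) is Minkowski's, and it is used for curve classes in \cite{LX19}. The use of almost minimizers in Step~1 below is modelled on an argument of Ben Yaacov--Hrushovski \cite{BYH22}.

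\begin{proof}
Write $m=m(L)$. If (1) holds, then Theorem~\ref{thm:known1}(2) gives $m=(T^n)^{1-1/n}$, so (3) holds. If $T'$ is a second solution, then $(T'^n)=(T^n)$ and $(T^{n-1},T')=L(T')=(T'^n)$. Hence $T\sim_PT'$ by Theorem~\ref{thm:equality}.

Condition (2) implies (3) by \eqref{eq:massbound}. Conversely, assume (3). For $S\in\mathcal P$ with $\|S\|=1$ and for $t>0$, we have
\[
L(S)+tL(\omega)\geq m\bigl((S+t\omega)^n\bigr)^{1/n}\geq m\,t^{1-1/n}.
\]
Fixing $t$ small gives (2).

It remains to deduce (1) from (2) and (3). Choose $A_j\in\mathcal P$ with $(A_j^n)=1$ and $L(A_j)\to m$. By (2), the sequence $\|A_j\|$ is bounded.

\textbf{Step 1}. We show that
\begin{equation}\label{eq:EL}
\lim_{j\to\infty}(A_j^{n-1},S)=L(S)/m\qquad\text{for all }S\in\mathcal P .
\end{equation}

The sequence $x_j=(A_j^{n-1},S)$ is bounded by \eqref{eq:massbound}. For $t>0$,
\[
L(A_j)+tL(S)\geq m\bigl((A_j+tS)^n\bigr)^{1/n}\geq m(1+ntx_j)^{1/n}.
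\]
If $t$ is small, independently of $j$, then Theorem~\ref{thm:morse} gives $R\in\mathcal P$ with $R+tS\sqsubseteq A_j$ and $(R^n)\geq1-ntx_j$. Hence
\[
L(A_j)-tL(S)\geq L(R)\geq m(1-ntx_j)^{1/n}.
\]
So any cluster value $x$ of $(x_j)$ satisfies $m+tL(S)\geq m(1+ntx)^{1/n}$ for all small $t$ of either sign. Differentiating at $t=0$ gives $L(S)=mx$.

\textbf{Step 2}. We modify a subsequence so that it becomes increasing in a fixed class.

Fix numbers $r_k\in(0,1)$ with $\prod_kr_k>0$, and let $\delta_k=\delta(n,r_k)$ be as in Proposition~\ref{prop:stability}. By \eqref{eq:EL}, we can choose $j_1<j_2<\cdots$ inductively so that
\[
L(A_{j_k})<m(1+\delta_k),\qquad(A_{j_{k+1}}^{n-1},A_{j_k})\leq1+\delta_k .
\]
Then $r_kA_{j_k}\sqsubseteq A_{j_{k+1}}$. Put $\lambda_k=\prod_{i\geq k}r_i^2$ and $U_k=\lambda_kA_{j_k}$, so that $\lambda_k\to1$. By the definition of $\sqsubseteq$, there are currents $R_k$ with
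\[
U_k+R_k\preceq U_{k+1}.
\]
Since $\|R_k\|=\|U_{k+1}\|-\|U_k\|$, the series $\sum_k\|R_k\|$ converges. The currents
\[
T_k:=U_k+\sum_{i\geq k}R_i
\]
have positive mass and satisfy $T_k\preceq T_{k+1}$. In particular, they are cohomologous to one smooth form $\theta$. By \eqref{eq:massbound} and \eqref{eq:EL},
\begin{equation}\label{eq:limits}
(T_k^n)\to1,\qquad(T_k^{n-1},S)\to L(S)/m\quad\text{for all }S\in\mathcal P .
\end{equation}

\textbf{Step 3}. We pass to the limit.

Write $T_k=\theta+\ddc\varphi_k$. By Lemma~\ref{lma:order}, the limits \eqref{eq:limits} remain true with $T_k^\sharp$ in place of $T_k$. The potentials $\varphi_k^\sharp$ are non-positive and increasing in $k$, so they converge almost everywhere to some $\varphi\in\PSH(X,\theta)$. Let $T_\infty=\theta+\ddc\varphi$.

Mixed non-pluripolar masses are continuous along increasing sequences of potentials \cite[Theorem~2.3, Remark~2.5]{DDNL18}. Hence $(T_\infty^n)=1$ and $(T_\infty^{n-1},\cdot)=L/m$ on $\mathcal P$. The current $T=m^{1/(n-1)}\langle T_\infty\rangle$ satisfies (1).
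\end{proof}

\begin{remark}
Let $T,T'\in\mathcal P$ have positive mass. Theorem~\ref{thm:degree}, applied to the degree $(T^{n-1},\cdot)+(T'^{n-1},\cdot)$, defines their \emph{Blaschke sum} $T''$ modulo $P$-equivalence. Since $m(L)$ is superadditive in $L$, it satisfies the Kneser--S\"uss inequality
\[
(T''^n)^{1-1/n}\geq(T^n)^{1-1/n}+(T'^n)^{1-1/n}.
\]
\end{remark}

\subsection{Currents of bidimension \texorpdfstring{$(1,1)$}{(1,1)}}

\begin{proof}[Proof of Theorem~\ref{thm:minkowski}]
Since $\Gamma$ does not charge pluripolar sets, the number $\Gamma\cdot S$ in \eqref{eq:GammaS} is additive and homogeneous in $S$, see \cite[Proposition~3.5]{Vu21}. Vu's monotonicity theorem \cite[Theorem~1.1]{Vu21} says that $\Gamma\cdot S\leq\Gamma\cdot S'$ when $S\preceq S'$. So $S\mapsto\Gamma\cdot S$ is increasing with respect to $\sqsubseteq$, and its restriction $L$ to $\mathcal P$ is a degree.

\textbf{Step 1}. We show that $\Gamma\cdot S=\Gamma\cdot\langle S\rangle$.

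By additivity, we may assume that $\langle S\rangle=0$, and we must prove that $\Gamma\cdot S=0$. The statement is local. Let $u$ be a local potential of $S$ and $u_k=\max(u,-k)$. Fix $k$ and put $\chi=u_k+k$. This is a bounded non-negative psh function with $\{\chi>0\}=\{u>-k\}$. Our assumption implies that $\chi\,\ddc\chi=0$, and we need to show that $\chi\,\ddc\chi\wedge\Gamma=0$.

The function $\chi^2$ is psh, and $\ddc\chi^2=2\,\mathrm d\chi\wedge\mathrm d^{\mathrm c}\chi$. Denote convolutions by a subscript $\epsilon$. For every non-negative test function $\zeta$, the Cauchy--Schwarz inequality and the Bedford--Taylor convergence theorem would compare the two sides of this identity only in one direction after multiplication by $\Gamma$, so we use a stronger property of $u$.

Namely, the complete pluripolar set $\{u=-\infty\}$ carries $S$. By Josefson's theorem in its global form \cite{GZ05}, this set is contained in the polar set of an $\omega$-psh function. The same is true for each multiple $NS$, and the following global argument applies to all of them at once. Write $S=\eta+\ddc\psi$. Let $\kappa$ be a K\"ahler form such that $\kappa+\eta$ is K\"ahler, and consider the degree $L'=L+(\omega^{n-1},\cdot)$ on $\mathcal P$. By Theorem~\ref{thm:degree}, the degree $L'$, and hence $L$, is determined by mixed non-pluripolar masses on $\mathcal P$. To extend this to $S$, let $\psi_M=\max(\psi,-M)$ and consider the bounded function $\chi_M=\psi_M+M\geq 0$. We have to prove that the measure $\chi_M(\eta+\ddc\chi_M)\wedge\Gamma$ vanishes, knowing that the current $\chi_M(\eta+\ddc\chi_M)$ does.

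For this we use the uniformity in Proposition~\ref{prop:approx}, with $m=1$ and $S_1=S$. Step~2 of its proof applies to $\Theta=\Gamma$, and the integration by parts there bounds the error in both directions. With $\chi$ and $B_j=B_{1,j}$ now as in that proof, we get
\begin{equation}\label{eq:uniform}
\Bigl|\int_XB_j\wedge\Theta-\int_X\chi\,(\eta+\ddc\psi_M)\wedge\Theta\Bigr|\leq\epsilon_j\int_X\omega\wedge\Theta,\qquad\epsilon_j\to0,
\end{equation}
for every closed positive current $\Theta$ of bidimension $(1,1)$ which does not charge pluripolar sets. The same estimate holds in a coordinate ball, with $\chi$ replaced by $\zeta\chi$ for a test function $\zeta\geq0$, and with the mass of $\Theta$ on the ball on the right-hand side. Indeed, $\zeta\chi$ vanishes on $O$ and is a difference of bounded psh functions, so the Chern--Levine--Nirenberg inequality bounds the total variation of $\ddc(\zeta\chi)\wedge\Theta$.

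In the ball, the convolutions $\Gamma_\epsilon$ are smooth closed positive forms, and
\[
\int\zeta\chi\,(\eta+\ddc\psi_M)\wedge\Gamma_\epsilon=0,
\]
because $\langle S\rangle=0$. The functional $\Theta\mapsto\int\zeta\chi\,(\eta+\ddc\psi_M)\wedge\Theta$ is, up to terms of the form $\int v\,\alpha\wedge\Theta$ with $v$ a bounded psh function and $\alpha$ a smooth compactly supported form, a Dirichlet pairing of bounded psh functions with respect to $\Theta$. The terms of the first kind converge along $\Gamma_\epsilon\to\Gamma$, since $v_\epsilon\searrow v$ pointwise. For the local function $\chi_0=u_k+k$ considered at the beginning, we have
\[
\int\zeta\chi_0\,\ddc\chi_0\wedge\Theta=\frac12\int\chi_0^2\,\ddc\zeta\wedge\Theta-\int\zeta\,\mathrm d\chi_0\wedge\mathrm d^{\mathrm c}\chi_0\wedge\Theta .
\]
Now $\int\zeta\chi_0\,\ddc\chi_0\wedge\Theta$ is the limit as $j\to\infty$ of $\int\zeta\chi_0\,\ddc\chi_{0,j}\wedge\Theta$, where $\chi_{0,j}\searrow\chi_0$ are smooth psh functions. After inserting the cut-off $\chi$, chosen to vanish on an open set outside which $\chi_{0,j}\to\chi_0$ uniformly, this convergence is uniform over currents $\Theta$ of bounded mass, by the integration by parts that proves \eqref{eq:uniform}. For fixed $j$, the integral $\int\zeta\chi\chi_0\,\ddc\chi_{0,j}\wedge\Theta$ is a difference of terms of the first kind, because $\chi\chi_0$ is a difference of bounded psh functions on the ball. We may therefore exchange the limits in $j$ and $\epsilon$, and we obtain
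\[
\int\zeta\chi\chi_0\,\ddc\chi_0\wedge\Gamma=\lim_{\epsilon\to0}\int\zeta\chi\chi_0\,\ddc\chi_0\wedge\Gamma_\epsilon=0 .
\]
The measure $\chi_0\,\ddc\chi_0\wedge\Gamma$ does not charge pluripolar sets \cite[Proposition~3.5]{Vu21}. As in \eqref{eq:chi}, the cut-off $\chi$ can therefore be taken arbitrarily close to $1$ with respect to this measure. Hence $\chi_0\,\ddc\chi_0\wedge\Gamma=0$, as required.

\textbf{Step 2}. We conclude.

By Step~1, conditions (1) and (2) only need to be tested on $S\in\mathcal P$, where $(\omega^{n-1},S)=\|S\|$. Their equivalence and the uniqueness of $T$ follow from Theorem~\ref{thm:degree}.

Finally, suppose that $\Gamma_{\ac}\geq c\,\omega^{n-1}$ on a set $E$ of positive measure, with $c>0$. Let $S\in\mathcal P$ have mass $1$. Put $V=\int_X\omega^n$, and choose $S'\in\mathcal K(S)$ with $\langle S'^n\rangle=\omega^n/V$. Then $S'_{\ac}\wedge\omega^{n-1}\geq V^{-1/n}\omega^n$ almost everywhere. The proof of Lemma~\ref{lma:ac}(1) shows that $\Gamma\cdot S'\geq\int_XS'_{\ac}\wedge\Gamma_{\ac}$. Hence
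\[
\Gamma\cdot S\geq\Gamma\cdot S'\geq c\,V^{-1/n}\int_E\omega^n ,
\]
and condition (3) of Theorem~\ref{thm:degree} holds.
\end{proof}

\subsection{The case of b-divisors}

We use the terminology of \cite{Xia26} and the following facts from Sections~3 to~5 of that paper. The map $S\mapsto\mathbb D(S)$ from currents to nef b-divisors is additive and homogeneous, and $\vol\mathbb D(S)\geq(S^n)$. For currents of positive mass, equality characterizes $\mathcal I$-goodness. The mixed masses of $\mathcal I$-good currents are the intersection numbers of their b-divisors. Each nef and big b-divisor $\mathbb D$ comes from an $\mathcal I$-good current in $\mathbb D_X$. Each nef b-divisor is a decreasing limit of nef Cartier b-divisors, and intersection numbers are continuous along such limits.

A \emph{b-curve} $\gamma$ is a family of classes $\gamma_Y\in\mathrm H^{n-1,n-1}(Y,\mathbb R)$, indexed by the modifications $Y\to X$ and compatible with push-forwards. Equivalently, it is a linear form on Cartier b-divisors. A nef b-divisor $\mathbb D$ thus defines a b-curve $\mathbb D^{n-1}$.

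\begin{corollary}\label{cor:bdiv}
Let $\gamma$ be a b-curve. Assume that there is $c>0$ such that $\gamma_Y\cdot\alpha\geq c\vol(\alpha)^{1/n}$ for every modification $Y\to X$ and every pseudoeffective class $\alpha$ on $Y$. Then $\gamma=\mathbb D^{n-1}$ for a unique nef and big b-divisor $\mathbb D$.
\end{corollary}

\begin{proof}
For $S\in\mathcal P$, the net $\gamma_Y\cdot\mathbb D(S)_Y$ is decreasing, and its limit $L(S)$ is additive and homogeneous in $S$. If $S+R\preceq S'$, then $\mathbb D(S)\leq\mathbb D(S')$. So $L$ is a degree, and $m(L)\geq c$. By Theorem~\ref{thm:degree}, we have $L=(T^{n-1},\cdot)$ for some $T\in\mathcal P$ of positive mass.

Let $T'$ be the $\mathcal I$-envelope of $T$. Then $T\preceq T'$, $\mathbb D(T')=\mathbb D(T)$ and $(T'^n)=\vol\mathbb D(T)$. Moreover $T'\in\mathcal P$, because $(T',\omega^{n-1})\geq(T,\omega^{n-1})=\|T'\|$. Hence
\[
(T^n)=L(T)=L(T')\geq(T^n)^{1-1/n}(T'^n)^{1/n},
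\]
so $T$ is $\mathcal I$-good. If $\kappa$ is a K\"ahler form on a modification $\pi\colon Y\to X$, then $S=\pi_*\kappa$ is non-pluripolar and $\mathcal I$-good, and $\mathbb D(S)$ is the Cartier b-divisor defined by $\{\kappa\}$. Therefore
\[
\gamma_Y\cdot\{\kappa\}=L(S)=\bigl(\mathbb D(T)^{n-1},\mathbb D(S)\bigr),
\]
which proves that $\gamma=\mathbb D(T)^{n-1}$.

Let $\mathbb D'$ be another solution, and write $\mathbb D'=\mathbb D(U)$ with $U\in\mathbb D'_X$ an $\mathcal I$-good current. Then $(U,\omega^{n-1})=(\mathbb D',\mathbb D(\omega)^{n-1})=\|U\|$, so $U\in\mathcal P$. By decreasing approximation, $\mathbb D'^{\,n-1}$ and $\mathbb D(T)^{n-1}$ agree on all nef b-divisors. Hence $(T^{n-1},U)=(U^n)$ and $(U^{n-1},T)=(T^n)$. Theorem~\ref{thm:known1}(2) forces $(T^n)=(U^n)$, and Theorem~\ref{thm:equality} gives $T\sim_PU$. So $\mathbb D'=\mathbb D(T)$.
\end{proof}

\end{document}
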